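# Minimax estimation of manifolds under Gaussian noise of unknown covariance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Additive Gaussian noise is the standard model for data scattered around a manifold, yet the best possible accuracy for recovering the manifold has remained unknown. For manifolds of positive reach and known noise, Genovese, Perone-Pacifico, Verdinelli and Wasserman placed the minimax Hausdorff risk between $(\log n)^{-1}$ and roughly $(\log n)^{-1/2}$. We show that it is of order $(\log n)^{-1}$ when unbounded manifolds are allowed, and of order $(\log\log n/\log n)^2$ for compact manifolds. More generally, we determine the risk up to constant factors for every smoothness $\beta\ge2$ and every noise level from zero to a constant. The rates are attained without knowing the noise level and, for compact manifolds, with an arbitrary unknown noise covariance matrix. The noise is separated from the geometry by a local characteristic function, which in normal directions is governed by its Gaussian part.

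*Keywords:* manifold estimation, deconvolution, Hausdorff distance, minimax rate, local characteristic function.

## 1. Introduction

Low-dimensional manifolds are a common model for the structure of multivariate data. When the data lie exactly on a $d$-dimensional manifold of positive reach, it can be recovered in Hausdorff distance at the rate $(\log n/n)^{2/d}$, and no faster [Genovese et al. (2012a); Kim and Zhou (2015)]. Aamari and Levrard (2019) treat smoother manifolds.

Measured data, however, only lie near the manifold. Polynomial rates are available for bounded noise that is normal, or nearly normal, to it [Genovese et al. (2012b); Puchkin and Spokoiny (2022)]. Measurement error is more often modeled as additive and Gaussian, and its covariance is seldom given. This raises two questions: how accurately can a manifold be recovered under Gaussian noise, and does one need to know the noise?

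To be precise, we observe independent copies $Y_1,\dots,Y_n$ of
$$Y=X+\Sigma^{1/2}Z\in\mathbb R^D. \tag{1.1}$$
Here $Z\sim\mathcal N(0,I_D)$ is independent of $X$, and the law $G$ of $X$ is carried by a $d$-dimensional manifold $M$. For a fixed ball $B_R$ centered at the origin, the loss is
$$\ell(M,M')=\max\Big\{\sup_{x\in M\cap B_R}\operatorname{dist}(x,M'),\ \sup_{x\in M'\cap B_R}\operatorname{dist}(x,M)\Big\}. \tag{1.2}$$
This is the Hausdorff distance when both sets lie in $B_R$.

The minimax problem for (1.1) was posed by Genovese et al. (2012a). They localize the loss by intersecting both sets with a compact set. We use (1.2) because it remains stable when $M$ grazes the boundary of that set. Their work leaves two matters open:

- Their lower bound is $(\log n)^{-1}$, while their upper bound is $(\log n)^{-1/2+\varepsilon}$ for any $\varepsilon>0$.
- Their lower bound uses unbounded manifolds, so it does not determine the rate for compact ones.

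There has since been progress in several directions. Capitao-Miniconi, Gassiat and Lehéricy (2023) allow unknown noise with two independent blocks of coordinates. Under an identifiability condition, they estimate compact supports at the rate $(\log n)^{-1}$, up to powers of $\log\log n$. Fefferman et al. (2023) handle large isotropic noise when $M$ lies on the boundary of its convex hull. For isotropic noise of small standard deviation $\sigma$, Fefferman et al. (2019) obtain the error $O(\sigma^2)$ from sufficiently many observations. Yao et al. (2023) obtain $O(\sigma^2\log(1/\sigma))$ from $n\asymp\sigma^{-(d+3)}$ observations. To our knowledge, the following gaps remain:

- None of these bounds is matched by a lower bound for smooth manifolds under Gaussian noise.
- The transition from small to large noise is not described, and an arbitrary unknown $\Sigma$ is not covered.

In this paper we close these gaps. For compact manifolds of smoothness $\beta$ and $\sigma^2=\|\Sigma\|$, the minimax risk is of order
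$$\Big(\frac{\log n}{n}\Big)^{\beta/d}+\Big(\frac{\sigma^2\log n}{n}\Big)^{\beta/(2\beta+d)}+\Big(\frac{\log(1+\sigma\sqrt L)}{L}\Big)^{\beta},\qquad L=\log\Big(e+\frac{n\sigma^{d+2\beta-2}}{\log n}\Big).$$
For possibly unbounded manifolds and isotropic noise, the last term becomes $(\sigma/\sqrt L)^\beta$. In neither case does knowing $\Sigma$ improve the rate.

Our preliminary bound on the unknown noise (Lemma A.3) adapts an idea from the test of Kong, Liu and Jing (2015). They detect a Brownian component among jumps through a local characteristic function, building on Todorov and Tauchen (2012) and Jacod and Todorov (2014). Global characteristic functions were used to identify a Gaussian variance by Butucea and Matias (2005), Jacod and Reiss (2014) and Kotekal and Gao (2024). We also borrow minimum distance estimation [Yatracos (1985)], local polynomial descriptions of a manifold [Aamari and Levrard (2019)] and Fourier extrapolation for compactly supported laws [Meister (2007)]. The scale $\log\log n/\log n$ also arises for bounded mixing distributions [Wu and Yang (2020)].

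Section 2 explains the method and defines the estimator. Section 3 states the assumptions and results, and Section 4 concludes. All proofs are in the Appendix.

We write $T_x$ for the tangent space at $x\in M$, $\pi_x$ for the orthogonal projection onto it, and $\|\cdot\|$ for the operator norm. For a measure $\mu$, we put $\mu g=\int g\,d\mu$ and denote its characteristic function by $\hat\mu$. A model is a triple $\theta=(M,G,\Sigma)$, the corresponding law of $Y$ is $P_\theta$, and $\mathbb P_n$ is the empirical measure.

## 2. Methodology

This section only motivates the construction. One step uses the observation that, at high frequency, a Gaussian component determines the size of a characteristic function. In Kong, Liu and Jing (2015) the competing component is a jump process. Here it is the signal $X$.

As a simple example, let $M$ be flat and let $v$ be a unit normal. Then $v\cdot X$ is constant, so that, whatever $G$ is,
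$$-\frac{2}{u^2}\log\big|\mathbb E e^{iu\,v\cdot Y}\big|=v^\top\Sigma v. \tag{2.1}$$

A curved manifold is flat only locally, so we replace blocks of time by windows in space. Fix a strictly positive Schwartz function $K$ whose Fourier transform is supported in $B_1$. For instance, convolve a Gaussian density with $|\psi|^2$, where $\psi\ne0$ has a smooth Fourier transform supported in $B_{1/2}$. For $x\in M$, a unit vector $v\perp T_x$ and a small width $\rho$, define the local characteristic function
$$\Lambda_\mu(u)=\rho^{-d}\int K\Big(\frac{y-x}{\rho}\Big)\cos\Big(\frac{u\,v\cdot(y-x)}{\rho}\Big)\mu(dy). \tag{2.2}$$
Within the window, $M$ has thickness $O(\rho^2)$ in the direction $v$. We shall see that
$$\Lambda_\mu(u)\ \begin{cases}\ge c-Cu^2\rho^2,&\text{if }\mu=G,\\ \le C/u,&\text{if }\mu=G*\mathcal N(0,\rho^2vv^\top).\end{cases} \tag{2.3}$$
Thus, for a large fixed $u$, (2.2) detects a Gaussian component.

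A natural plan is to estimate $\Sigma$ by a global statistic such as (2.1), deconvolve, and then locate $M$. This is not accurate enough. An error $\tau$ in the covariance can move a local average at scale $r$ by $\tau/r$, so accuracy $r^\beta$ calls for $\tau=O(r^{\beta+1})$. At frequency $1/r$, a curved signal typically biases (2.1) by at least the order $r^2$.

We therefore compare two candidate models directly. Let $V_1$ and $V_2$ be the positive and negative parts of $\Sigma_1-\Sigma_2$, and put
$$\Gamma=\Sigma_1-V_1=\Sigma_2-V_2,\qquad \nu_i=G_i*\mathcal N(0,V_i),\qquad \tau=\|\Sigma_1-\Sigma_2\|.$$
Then
$$\hat\nu_i(u)=e^{u^\top\Gamma u/2}\hat P_{\theta_i}(u),\qquad i=1,2. \tag{2.4}$$
If both models fit the data, $\hat\nu_1$ and $\hat\nu_2$ nearly agree on a band of frequencies. In a leading eigendirection of $\Sigma_1-\Sigma_2$, one of the $\nu_i$ has a Gaussian component of variance $\tau$ and the other has no noise at all. By (2.3), $\tau$ must be small. Local polynomial comparisons then improve the bounds on $\tau$ and $\ell(M_1,M_2)$ together.

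It remains to measure fit in a way that controls all windows at once. Let $k$ be the largest integer strictly smaller than $\beta$. Let $\mathcal H$ consist of the sets $B\cap\{f>0\}$, where $B$ is a possibly unbounded axis-parallel box and $f$ is a polynomial of degree at most $k$. Put
$$\Delta(P,P')=\sup_{H\in\mathcal H}\big|\sqrt{P(H)}-\sqrt{P'(H)}\big|.$$
Given a class $\Theta$ of models, our estimator is any $\hat\theta=(\hat M,\hat G,\hat\Sigma)\in\Theta$ such that
$$\Delta(\mathbb P_n,P_{\hat\theta})\le\inf_{\theta\in\Theta}\Delta(\mathbb P_n,P_\theta)+1/n. \tag{2.5}$$

## 3. Main results

### 3.1. Model assumptions

Fix integers $1\le d<D$ and real numbers $\beta\ge2$, $R\ge4$ and $A\ge1$.

**Assumption 3.1.** The set $M$ is closed, and is a $d$-dimensional $C^2$ submanifold without boundary whose reach is at least $1/A$. For each $x\in M$ there is a polynomial map $Q_x:T_x\to T_x^\perp$ of degree at most $k$, with no constant or linear term and bounded by $A$ on the unit ball, such that
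$$|y-x-t-Q_x(t)|\le A|y-x|^\beta\qquad\text{for all }y\in M,\text{ where }t=\pi_x(y-x).$$

**Assumption 3.2.** The law $G$ has a density with respect to the volume measure of $M$. This density is at most $A$ everywhere and at least $1/A$ on $M\cap B_{2R}$.

**Assumption 3.3.** We have $\|\Sigma\|\le A^2$, and one of the following holds:

- (c) $M\subset B_R$, and $\Sigma$ is any positive semidefinite matrix.
- (u) $M\cap B_R\neq\emptyset$, and $\Sigma$ is a multiple of the identity.

We denote the two resulting classes by $\Theta_c$ and $\Theta_u$, and let $\star$ stand for either $c$ or $u$.

The reach is the largest distance within which every point has a unique nearest point in $M$. For $\beta=2$, the second part of Assumption 3.1 follows from the first, with $Q_x=0$ [Federer (1959), Theorem 4.18]. For $\beta>2$, it holds when the local graphs of $M$ have bounded $C^\beta$ norms. Assumption 3.2 requires no smoothness of the density.

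Some restriction on $\Sigma$ is necessary in case (u). Indeed, $\mathcal N(0,I_2)$ arises from a Gaussian signal on either coordinate axis, with noise along the other.

### 3.2. Main theorems

For $0\le\sigma\le A$, let
$$N=\frac{n\sigma^{d+2\beta-2}}{\log n},\qquad L=\log(e+N),\qquad h_1=\Big(\frac{\log n}{n}\Big)^{1/d},\qquad h_2=\Big(\frac{\sigma^2\log n}{n}\Big)^{1/(2\beta+d)},$$
$$h_c(\sigma)=\max\Big\{h_1,h_2,\frac{\log(1+\sigma\sqrt L)}{L}\Big\},\qquad h_u(\sigma)=\max\Big\{h_1,h_2,\frac{\sigma}{\sqrt L}\Big\}.$$
Note that $h_c\le h_u$, and that both tend to zero uniformly in $\sigma$ as $n\to\infty$. The constants $c,C,n_0$ below depend on $d,D,\beta,R,A$, but not on $\sigma$.

We begin with a deterministic stability theorem.

**Theorem 3.1.** *For every $C_0$ there are $C$ and $n_0$ with the following property. Let $n\ge n_0$, and let $\theta_1,\theta_2\in\Theta_\star$ satisfy $\Delta(P_{\theta_1},P_{\theta_2})\le C_0\sqrt{\log n/n}$. With $\sigma^2=\|\Sigma_1\|$ and $h=h_\star(\sigma)$,*
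$$\ell(M_1,M_2)\le Ch^\beta,\qquad \|\Sigma_1-\Sigma_2\|\le Ch^\beta\{h^\beta+(\sigma\wedge h)\}. \tag{3.1}$$

This yields the upper bound.

**Theorem 3.2.** *Define $\hat\theta$ by (2.5) with $\Theta=\Theta_\star$. Let $n\ge n_0$, $\theta\in\Theta_\star$, $\sigma^2=\|\Sigma\|$ and $h=h_\star(\sigma)$. With probability at least $1-n^{-2\beta}$,*
$$\ell(\hat M,M)\le Ch^\beta,\qquad \|\hat\Sigma-\Sigma\|\le Ch^\beta\{h^\beta+(\sigma\wedge h)\}.$$
*The same bounds hold in expectation.*

The bound for the manifold cannot be improved, even when the noise is known.

**Theorem 3.3.** *Suppose that $A$ exceeds a constant $A_0(d,D,\beta,R)$. For $n\ge n_0$ and $0\le\sigma\le A$,*
$$\inf_{\tilde M}\ \sup_{\theta\in\Theta_\star:\ \Sigma=\sigma^2I_D}\mathbb E_\theta\,\ell(\tilde M,M)\ge c\,h_\star(\sigma)^\beta,$$
*where the infimum is over all set-valued estimators.*

Combining the last two theorems gives the following.

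**Corollary 3.1.** *For $A\ge A_0$, the minimax risk over $\{\theta\in\Theta_\star:\|\Sigma\|=\sigma^2\}$ is of order $h_\star(\sigma)^\beta$, whether or not $\Sigma$ is known. In particular, for $\beta=2$ and fixed $\sigma>0$, it is of order*
$$\frac1{\log n}\quad\text{on }\Theta_u,\qquad\qquad\Big(\frac{\log\log n}{\log n}\Big)^2\quad\text{on }\Theta_c.$$

**Remark 3.1.** There are three regimes. If $\sigma\le(\log n/n)^{\beta/d}$, the noiseless rate holds. From there up to $\sigma=(\log n/n)^{1/(d+2\beta-2)}$, the rate is that of nonparametric regression in the supremum norm. Beyond this point deconvolution dominates, and compactness helps once $\sigma^2\log n\to\infty$.

For $\beta=2$ and $n\asymp\sigma^{-(d+3)}$, the setting of Yao et al. (2023), the optimal error is $\sigma^2/\log(1/\sigma)$.

### 3.3. Choice of tuning parameters

The estimator uses only the constants defining the class. It needs no bandwidth, frequency cutoff or pilot estimate of the noise, and $\hat M$ itself satisfies Assumption 3.1.

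The bounds of Theorem 3.2 hold on a single event for all solutions of (2.5). To obtain a measurable version, add independent $\mathcal N(0,n^{-2\beta}I_D)$ noise to the data and to the models. This changes $h_\star$ by a bounded factor. All model laws then have densities, so one can take the first solution of (2.5) in a countable family that is dense in total variation.

## 4. Conclusion and discussion

We have determined the minimax rate of manifold estimation under Gaussian noise at all bounded noise levels, and shown that an unknown covariance costs at most a constant factor. Some questions are not answered here:

- The estimator (2.5) optimizes over a class of manifolds. We give no efficient algorithm for it, and hence no numerical study. We also do not track the dependence of the constants on $D$.
- The bound on $\hat\Sigma$ suffices for recovering $M$, but we do not claim that it is optimal.
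- The smoothness $\beta$ is assumed known.

## Appendix: Proofs of main theorems

Throughout, $n$ is large and the constants $c,C$ may change from line to line.

We use one standard consequence of positive reach [Federer (1959); Niyogi, Smale and Weinberger (2008)]. There is $r_0=r_0(A)\le1$ such that, for every $x\in M$, the set $M\cap B(x,2r_0)$ is the graph of a $1$-Lipschitz map over a subset of $T_x$ containing the ball of radius $r_0$. With Assumption 3.2, this gives, for all $x\in\mathbb R^D$ and $r>0$,
$$G(B(x,r))\le Cr^d,\qquad\int(1+|y-x|/r)^{-d-1}G(dy)\le Cr^d. \tag{A.1}$$
These bounds pass to the convolution of $G$ with any probability law. Also, for $x\in M\cap B_{3R/2}$, $r\le r_0$ and Borel $F\ge0$,
$$\int_{B(x,2r)}F(\pi_x(y-x))\,G(dy)\ge c\int_{t\in T_x,\ |t|\le r}F(t)\,dt. \tag{A.2}$$

### A.1. Proof of the upper bounds

Fix $\theta_1,\theta_2$ as in Theorem 3.1. Write $P_i=P_{\theta_i}$ and $\epsilon=C_0\sqrt{\log n/n}$, and recall the notation of (2.4). In Lemmas A.1–A.5 we put
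$$\sigma^2=\max(\|\Sigma_1\|,\|\Sigma_2\|),$$
so that the two models play symmetric roles. Both $\tau$ and $\|\Gamma\|$ are at most $\sigma^2$, since each is the norm of a difference of positive semidefinite matrices of norm at most $\sigma^2$.

The plan is as follows. Lemmas A.1 and A.2 show that $\nu_1$ and $\nu_2$ nearly agree down to the scale $h_u$. Lemma A.3 bounds $\tau$ through the local characteristic function. Lemma A.4 lowers the scale to $h_c$ in the compact case, and Lemma A.5 compares the manifolds.

For a function $S$ and a given center $x$, write $S_r(y)=S((y-x)/r)$. Put $\eta=\eta(r)=\epsilon r^{-d/2}$. For $r\ge h_1\vee h_2$,
$$\eta=C_0(h_1/r)^{d/2},\qquad \eta\sigma\le C_0r^\beta. \tag{A.3}$$

**Lemma A.1.** *Let $S$ range over a bounded subset of the Schwartz space.*

*(i) We have $|(P_1-P_2)S_r|\le C\eta r^d$.*

*(ii) Let $f$ be a polynomial of degree at most $k$ and let $s>0$. Suppose that $\int_{B(x,\lambda r)}f^6\,dP_i\le C\lambda^Cr^ds^6$ for all $\lambda\ge1$ and $i=1,2$. Then $|(P_1-P_2)(S_rf^j)|\le C\eta r^ds^j$ for $j=1,2$.*

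*Proof.* A smooth partition of unity gives $S=\sum_{z\in\mathbb Z^D}S^z$, with $S^z$ supported in $z+(-1,1)^D$. With coordinatewise inequalities,
$$S^z(t)=\int\partial_1\cdots\partial_DS^z(w)\,1\{w\le t\le z+(1,\dots,1)\}\,dw.$$
Thus $S$ is a signed mixture of indicators of boxes with sides at most $2$. The total weight of the boxes attached to $z$ decays faster than any power of $|z|$. It therefore suffices to prove both bounds, up to a factor $\lambda^C$, with $S_r$ replaced by the indicator of a box $B\subset B(x,\lambda r)$.

For $H\in\mathcal H$,
$$|(P_1-P_2)(H)|\le\epsilon\big(\sqrt{P_1(H)}+\sqrt{P_2(H)}\big). \tag{A.4}$$
Taking $H=B$ and using (A.1) proves (i). For $H=B\cap\{\pm f>t\}$, Markov's inequality bounds the right side by $C\lambda^C\epsilon r^{d/2}\min\{1,(s/t)^3\}$. Integrating against $jt^{j-1}dt$ over $(0,\infty)$ proves (ii). ∎

Call $S$ a *window* if $S(t)=\int e^{iu\cdot t}\tilde S(u)\,du$ with $\tilde S$ smooth and supported in $B_1$. The product of $K$ and a polynomial is a window. Windows will always range over bounded subsets of the Schwartz space, on which the constants may depend.

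By (2.4), $\nu_iS_r=P_iS'_r$, where $\tilde S'(u)=\tilde S(u)e^{u^\top\Gamma u/(2r^2)}$. On $B_1$, the function $e^{u^\top\Gamma u/(2r^2)}-1$ and its derivatives of any fixed order are bounded by $C(\sigma/r)^2e^{\sigma^2/r^2}$. Applying Lemma A.1(i) to $S'-S$ gives
$$|(\nu_1-\nu_2)S_r-(P_1-P_2)S_r|\le C\eta r^d(\sigma/r)^2e^{\sigma^2/r^2}. \tag{A.5}$$

We say that a number $h_*$ with $h_1\vee h_2\le h_*\le Ch_u$ is a *resolution* if, for every bounded family of windows and all centers,
$$|(\nu_1-\nu_2)S_r|\le Cr^{d+\beta-1}\qquad\text{whenever }h_*\le r\le\sigma. \tag{A.6}$$

**Lemma A.2.** *In both classes, $2h_u$ is a resolution.*

*Proof.* Let $2h_u\le r\le\sigma$. Then $\sigma^2/r^2\le L/4$. Also $N\ge1$, because $h_2=\sigma N^{-1/(2\beta+d)}$. By (A.5) and Lemma A.1(i), the left side of (A.6) divided by $r^{d+\beta-1}$ is at most
$$CN^{-1/2}(\sigma/r)^{d/2+\beta+1}e^{\sigma^2/r^2}\le CN^{-1/2}e^{2\sigma^2/r^2}\le CN^{-1/2}(e+N)^{1/2}\le C.\qquad∎$$

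After exchanging the indices if necessary, we can choose a point $x$ and a unit vector $v$ such that
$$x\in M_2\cap B_R,\qquad v\perp T_x,\qquad V_1v=\tau v,\qquad V_2v=0. \tag{A.7}$$
In $\Theta_c$, take for $v$ an eigenvector of $\Sigma_1-\Sigma_2$ with eigenvalue $\tau$, and let $x$ maximize $v\cdot y$ over $M_2$. In $\Theta_u$ we have $V_1=\tau I_D$ and $V_2=0$, so any point of $M_2\cap B_R$ and any unit normal will do.

**Lemma A.3.** *If $h_*$ is a resolution, then $\tau\le Ch_*^2$.*

*Proof.* Assume $\tau>0$. Let $\rho=\min(\sqrt\tau,\rho_0)$, where $\rho_0\le r_0$ is a small constant chosen below.

We first check that $\|V_2\|\le\rho^2$. This is trivial in $\Theta_u$. In $\Theta_c$, it suffices to show that $\tau\le\rho_0^2$ for large $n$. If not, there are pairs of models with $\Delta(P_1,P_2)\to0$ and $\tau>\rho_0^2$. Along a subsequence, $G_i$, $\Sigma_i$ and $v$ converge, and the two limiting laws of $Y$ coincide. Cancel the common Gaussian factor from their characteristic functions along $v$. This shows that a bounded variable has a nondegenerate Gaussian convolution factor, which is impossible.

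Now consider (2.2), with $x,v$ from (A.7) and $u\ge1$. Positivity of $K$, (A.2) and $\|V_2\|\le\rho^2$ give $\Lambda_{\nu_2}(0)\ge c$. The noise in $\nu_2$ is orthogonal to $v$, and $|v\cdot(y-x)|\le C|y-x|^2$ on $M_2$. Hence (A.1) and $1-\cos z\le z^2/2$ give
$$\Lambda_{\nu_2}(u)\ge c-Cu^2\rho^2.$$

On the other hand, $\nu_1=\nu'*\mathcal N(0,\rho^2vv^\top)$ for a law $\nu'$ satisfying (A.1). For $\zeta\sim\mathcal N(0,1)$, one integration by parts in $\zeta$ yields
$$\big|\mathbb E\,K(t+\zeta v)\cos(u(v\cdot t+\zeta))\big|\le Cu^{-1}(1+|t|)^{-d-1}.$$
Therefore $|\Lambda_{\nu_1}(u)|\le C/u$. The constants so far do not depend on $u$ or $\rho_0$.

The integrand in (2.2) is a window at the scale $r=\rho/(u+1)\le\sigma$. If $r\ge h_*$, then (A.6) and $\beta\ge2$ imply
$$c-Cu^2\rho^2-C/u\le C_u\rho.$$
This is false if we first take $u$ large and then $\rho_0$ small. Hence $\rho<(u+1)h_*$. Since $h_*\to0$, it follows that $\sqrt\tau=\rho\le Ch_*$. ∎

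**Lemma A.4.** *In $\Theta_c$, there is a resolution $h_*\le Ch_c$.*

*Proof.* Put $w=\sigma\sqrt L$. If $w\le1$, then $h_u\le Ch_c$ and Lemma A.2 applies. Suppose $w>1$. Then $\sigma\ge c(\log n)^{-1/2}$, so $L\sim\log n$. Lemmas A.2 and A.3 give $\tau\le C/L$.

For any unit vector $\omega$, consider the entire function $F(z)=\hat\nu_1(z\omega)-\hat\nu_2(z\omega)$. The laws $P_i$ have uniformly sub-Gaussian tails. For real $z$, (A.4) therefore gives
$$|\hat P_1(z\omega)-\hat P_2(z\omega)|\le|z|\sum_\pm\int_0^\infty|(P_1-P_2)\{\pm\omega\cdot y>t\}|\,dt\le C|z|\epsilon.$$
By (2.4), $|F|\le CL\epsilon e^{L/8}\le e^{-L/4}$ on $[-T_0,T_0]$, where $T_0=L/(2w)$.

Let $T=c_*L/\log(1+w)$ with $c_*\le1/12$, so that $T\le L/8$ and $T\to\infty$. We claim that $|F|\le3e^{-T}$ on $[-T,T]$ if $c_*$ is small enough. We may assume $T>T_0$.

On the complex disc $|z|\le6T$,
$$|F(z)|\le2\exp(6RT+18\tau T^2)\le2e^{C_1T},$$
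where $C_1$ does not depend on $c_*$. Let $F_m$ be the Taylor polynomial of $F$ at zero of degree $m=\lceil(C_1+1)T\rceil$. Cauchy's estimates give
$$|F(z)-F_m(z)|\le e^{C_1T}\big(|z|/(6T)\big)^m,\qquad|z|\le T.$$
By Chebyshev's inequality for polynomials, the maximum of $|F_m|$ on $[-T,T]$ is at most $(2T/T_0)^m$ times its maximum on $[-T_0,T_0]$. Consequently,
$$\max_{[-T,T]}|F|\le(2T/T_0)^me^{-L/4}+2e^{C_1T}3^{-m}.$$
Here $2T/T_0\le1+w$, and $m\log(1+w)\le(C_1+2)c_*L\le L/8$ for small $c_*$. The right side is thus at most $e^{-L/8}+2e^{-T}$, which proves the claim.

For $r\ge1/T$, Fourier inversion now gives $|(\nu_1-\nu_2)S_r|\le Ce^{-T}\le Cr^{d+\beta-1}$. So $\max(h_1,h_2,1/T)$ is a resolution. ∎

**Lemma A.5.** *If $h_*$ is a resolution, then (3.1) holds with $h=h_*$ and the present $\sigma$.*

*Proof.* Let $r=C_*h_*$. By Lemma A.3 and (A.3), a large constant $C_*$ makes $\tau\le r^2$ and makes $\eta$ as small as needed. The constants in Steps 1–4 do not depend on $C_*$. Since $\tau\le r^2$, averaging a window at scale $r$ over $\mathcal N(0,V_i)$ preserves its rapid decay. We use this fact together with (A.1) repeatedly.

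*Step 1: a rough bound on the distance.* We have $|(\nu_1-\nu_2)K_r|\le C(\eta+r)r^d$. This follows from (A.6) if $r\le\sigma$, and from (A.5) and Lemma A.1(i) otherwise.

Center the window at $x\in M_2\cap B_R$. Then $\nu_2K_r\ge cr^d$ by (A.2), while
$$\nu_1K_r\le\frac{Cr^d}{1+\operatorname{dist}(x,M_1)/r}.$$
Hence $\operatorname{dist}(x,M_1)\le C_2r$. The same holds with the indices exchanged.

*Step 2: two test functions.* Take any $x\in M_2$ and $x_1\in M_1$ with $|x-x_1|\le C_2r$, at least one of them in $B_R$. Take any unit vector $v\perp T_x$, and put
$$f(y)=v\cdot\{y-x-Q_x(\pi_x(y-x))\}.$$
Define $p$ by letting $p(t/r)$ be the Taylor polynomial of degree $k$ at zero of $t\mapsto f(x_1+t+Q_{x_1}(t))$, $t\in T_{x_1}$. Here the objects at $x_1$ refer to $M_1$. Let $\delta=\sup_{|t|\le1}|p(t)|$, so that $|f(x_1)|\le\delta$. By Assumption 3.1,
$$\begin{aligned}|f(y)|&\le C|y-x|^\beta&&\text{on }M_2,\\ |f(y)-p(\pi_{x_1}(y-x_1)/r)|&\le C|y-x_1|^\beta&&\text{on }M_1.\end{aligned} \tag{A.8}$$
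For $|y-x_1|\le1$, the second bound uses Taylor's formula and $k+1\ge\beta$. For $|y-x_1|>1$, both terms are $O(|y-x_1|^k)$.

Let $q(y)=p(\pi_{x_1}(y-x_1)/r)/\delta$, with $q=0$ if $\delta=0$. With windows centered at $x$, put
$$g_1=K_r\,q\,f,\qquad g_2=K_r\,f^2.$$
As polynomials in $(y-x)/r$, both $q$ and $f/r$ have bounded coefficients. So $g_j/r^j$ is a rescaled window from a bounded family. We claim that
$$|(\nu_1-\nu_2)g_1|\le Cr^d(r^\beta+\eta\delta), \tag{A.9}$$
$$|(\nu_1-\nu_2)g_2|\le Cr^d\{r^{2\beta}+(\sigma\wedge r)r^\beta+\eta\delta^2\}. \tag{A.10}$$

If $r\le\sigma$, both follow from (A.6). Suppose $\sigma<r$, and let $s=\sigma+\delta+r^\beta$. Under either model, $Y\in B(x,\lambda r)$ implies $X\in B(x,\lambda'r)$, where $\lambda'=\lambda+|Z|$. On this event,
$$|f(X)|\le C(\delta+r^\beta)\lambda'^\beta,\qquad|f(Y)-f(X)|\le C\sigma\lambda'^k,$$
the first bound by (A.8). Conditioning on $Z$ and using (A.1) verifies the hypothesis of Lemma A.1(ii). That lemma and (A.5) give
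$$|(\nu_1-\nu_2)g_j|\le C\eta r^d(s^j+\sigma^2r^{j-2})\le C\eta r^ds^j.$$
Now (A.3) yields (A.9) and (A.10).

*Step 3: the distance in terms of $\tau$.* A second-order Taylor expansion in the centered noise gives $|\nu_ig_1-G_ig_1|\le Cr^d\tau/r$. By (A.8), $|G_2g_1|\le Cr^{d+\beta}$ and
$$G_1g_1\ge\delta\,G_1(K_rq^2)-Cr^{d+\beta}\ge cr^d\delta-Cr^{d+\beta}.$$
The last inequality uses (A.2), positivity of $K$, and the equivalence of norms on polynomials of degree at most $k$. Comparing with (A.9) and absorbing the term $\eta\delta$, we obtain
$$\delta\le C(r^\beta+\tau/r). \tag{A.11}$$
Steps 2 and 3 also hold with the indices exchanged.

*Step 4: the bound on $\tau$.* Take $x,v$ from (A.7), and take $x_1$ from Step 1.

Write the noise in $\nu_1$ as $\sqrt\tau\,\zeta v+\xi'$, with $\zeta\sim\mathcal N(0,1)$ independent of $\xi'$. We have $f(y+zv)=f(y)+z$ for real $z$. Moreover, $\mathbb E[(a+\sqrt\tau\zeta)^2;|\zeta|\le1]\ge c\tau$ for every real $a$. The event $\{X\in B(x_1,2r),\ |\xi'|\le\sqrt{2D}\,r\}$ has probability at least $cr^d$. On this event the window is bounded below when $|\zeta|\le1$. Hence
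$$\nu_1g_2\ge c\tau r^d.$$

The noise $\xi$ in $\nu_2$ is orthogonal to $v$, and $Q_x$ has no linear term. So for $X\in M_2$,
$$|f(X+\xi)|\le C(r^\beta+r|\xi|)\big(1+|X-x|/r+|\xi|/r\big)^\beta.$$
It follows that $\nu_2g_2\le Cr^d(r^{2\beta}+r^2\tau)$. Together with (A.10),
$$\tau\le C\{r^{2\beta}+(\sigma\wedge r)r^\beta+r^2\tau+\eta\delta^2\}.$$
By (A.11) and $\tau\le r^2$, we have $\delta^2\le C(r^{2\beta}+\tau)$. Since $r$ and $\eta$ are small, we conclude that
$$\tau\le Cr^\beta\{r^\beta+(\sigma\wedge r)\}. \tag{A.12}$$

*Step 5: conclusion.* Let $x_1\in(M_1\cap B_R)\setminus M_2$, and let $x$ be a nearest point of $M_2$. By Step 1, $|x-x_1|\le C_2r$. The vector $v=(x_1-x)/|x_1-x|$ is normal at $x$, and with this choice $f(x_1)=|x_1-x|$. By (A.11) and (A.12),
$$\operatorname{dist}(x_1,M_2)\le\delta\le Cr^\beta.$$
Exchanging the indices completes the proof. ∎

**Proof of Theorem 3.1.** Write $\sigma_1^2=\|\Sigma_1\|$, keep $\sigma$ as above, and put $\bar h=h_\star(\sigma)$. Lemmas A.2, A.4 and A.5 give (3.1) with $\sigma$ and $\bar h$. Since $\sigma^2\le\sigma_1^2+\tau$, it follows that
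$$\sigma\le C\max(\sigma_1,\bar h^\beta).$$
It therefore suffices to show that $\bar h\le Ch_\star(\sigma_1)$.

If $\sigma\le C\sigma_1$, replacing $\sigma$ by $\sigma_1$ changes $L$, and each term of $h_\star$, by a bounded factor.

If $\sigma\le C\bar h^\beta$, the third term in $\bar h$ is at most $\sigma$, which is smaller than $\bar h$. Then either $\bar h=h_1$, or $\bar h^{2\beta+d}=\sigma^2h_1^d\le C\bar h^{2\beta}h_1^d$. In both cases $\bar h\le Ch_1$. ∎

**Proof of Theorem 3.2.** Boxes and positivity sets of polynomials of bounded degree are Vapnik–Chervonenkis classes. Hence the shatter coefficient $\mathsf S(2n)$ of $\mathcal H$ grows polynomially in $n$.

We use the relative deviation inequalities of Vapnik and Chervonenkis [Boucheron, Bousquet and Lugosi (2005), Theorem 5.1]. They give, with probability at least $1-\alpha$, simultaneously for all $H\in\mathcal H$,
$$|\mathbb P_n(H)-P_\theta(H)|\le2\sqrt{\mathbb P_n(H)\vee P_\theta(H)}\ \sqrt{\frac{\log\mathsf S(2n)+\log(8/\alpha)}{n}}.$$
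With $\alpha=n^{-2\beta}$, this implies $\Delta(\mathbb P_n,P_\theta)\le C\sqrt{\log n/n}$. By (2.5) and the triangle inequality, Theorem 3.1 applies to the pair $(\theta,\hat\theta)$.

The two errors never exceed $2R$ and $A^2$, respectively, and $n^{-2\beta}\le h_1^{2\beta}$. This gives the bounds in expectation. ∎

### A.2. Proof of the lower bounds

**Proof of Theorem 3.3.** All manifolds below lie in $\mathbb R^{d+1}\subset\mathbb R^D$. Each is obtained from a fixed smooth compact hypersurface, or from a hyperplane, by a smooth displacement of amplitude $a=c_0r^\beta$ that varies on a small scale $r$. The displacement has $C^\beta$ norm at most $Cc_0$, and the signal law is the image of a fixed law.

For small $c_0$, the reach stays bounded below [Federer (1959), Theorem 4.19]. The local graphs have bounded $C^\beta$ norms by the inverse function theorem, and the density changes by a bounded factor. So Assumptions 3.1 and 3.2 hold for $A\ge A_0$.

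Call two manifolds *separated* if one of them has a point in $B_3$ at distance at least $a/2$ from the other. Since $R\ge4$, no set has loss less than $a/4$ with respect to both.

For Steps 1–3, fix a smooth compact convex hypersurface $M_0\subset B_2$ containing $I\times\{0\}$, where $I\subset\mathbb R^d$ is a cube centered at zero. Let $G_0$ be uniform on $M_0$. For $b$ supported in $I/2$, let $G_b$ be the image of $G_0$ when each point $(t,0)$, $t\in I$, is moved to $(t,b(t))$. Let $P_b=G_b*\mathcal N(0,\sigma^2I_D)$. These models belong to both classes. Our functions $b$ are $1$-Lipschitz, so two of them that differ by $a$ at some point give separated manifolds.

Fix a smooth $\phi$ supported in the open ball of radius $1/2$ in $\mathbb R^d$, with $0\le\phi\le\phi(0)=1$.

*Step 1: the term $h_1$.* We use an empty-cell argument, in the spirit of Kim and Zhou (2015). Take $r=c_1h_1$ and
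$$b(t)=a\sum_{j=1}^J\varepsilon_j\phi((t-t_j)/r),$$
with $J\asymp r^{-d}$ distinct points $t_j\in r\mathbb Z^d\cap(I/4)$ and independent uniform signs $\varepsilon_j$. For small $c_1$, each cell $\{|t-t_j|<r/2\}$ has probability at most $\log n/(4n)$.

The number of cells containing no $X_i$ has mean at least $Jn^{-1/2}\to\infty$. Its variance is at most its mean, because the indicators are negatively correlated. So an empty cell exists with probability tending to one. Given all the $X_i$, the noise and the other signs, the sign of the first empty cell is uniform. Every estimator therefore has loss at least $a/4$ with probability at least $1/2-o(1)$.

*Step 2: the case $0<N\le1$.* The third term of $h_\star$ is at most $\sigma\le h_2$. Take $r=h_2$, and let $b$ range over at least $n^c$ translates of $a\phi(\cdot/r)$ with disjoint supports. By convexity of the Kullback–Leibler divergence,
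$$n\,\mathrm{KL}(P_b\|P_0)\le Cna^2r^d/\sigma^2=Cc_0^2\log n.$$
For small $c_0$, Fano's inequality gives a risk of at least $ch_2^\beta$.

When $N>1$, we have $h_2=\sigma N^{-1/(2\beta+d)}\le C\sigma/L$. This is at most a constant times the third term of $h_\star$, so only that term remains to be treated.

*Step 3: the case $1<N\le1/\sigma$.* Here $\sigma\le n^{-c}$. Put $m=\lceil L\rceil$ and $r=\sigma/\sqrt{2m}$, and let
$$b(t)=a\binom{2m}{m}^{-1}\sum_{l=-m}^m(-1)^l\binom{2m}{m+l}\phi(t/r-le_1).$$
Then $b(0)=\|b\|_\infty=a$. The support has diameter at most $C\sigma\sqrt{\log(1/\sigma)}$, so at least $n^{c}$ translates with disjoint supports fit in $I/2$. Let $b$ denote any of them.

The Fourier transform of $b$ is bounded in modulus by $(ru_1)^{2m}$ times that of $a\phi(\cdot/r)$. Also $\sup_u(ru)^{2m}e^{-\sigma^2u^2/2}=e^{-m}$. Writing $\varphi_\sigma$ for the Gaussian density, Plancherel's identity gives
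$$\|b*\varphi_\sigma\|_2^2\le Ca^2r^de^{-2m},\qquad\text{while}\qquad\|b\|_2^2\le Cma^2r^d.$$

By convexity, it suffices to bound the divergence when $X=(t,b(t))$ with $t$ uniform on $I$. Let $W$ be the first $d$ coordinates of $Y$; its law does not depend on $b$. Given $W$, the next coordinate is a Gaussian location mixture. Let $t,t'$ be conditionally independent copies given $W$. Since $|b|\le\sigma$, the chi-square divergence of this mixture from $\mathcal N(0,\sigma^2)$ is
$$\mathbb E[e^{b(t)b(t')/\sigma^2}\mid W]-1\le\sigma^{-2}\,\mathbb E[b(t)\mid W]^2+\sigma^{-4}\,\mathbb E[b(t)^4\mid W].$$

On $\{W\in I\}$ we have $|\mathbb E[b(t)\mid W]|\le C|b*\varphi_\sigma(W)|$, because $1_I*\varphi_\sigma\ge c$ on $I$. On the complement, we use Jensen's inequality and $\mathbb E[b(t)^2;W\notin I]\le Ce^{-c/\sigma^2}\|b\|_2^2$. Altogether,
$$n\,\mathrm{KL}(P_b\|P_0)\le C\,\frac{na^2r^d}{\sigma^2}\Big\{e^{-2m}+m\Big(\frac{a^2}{\sigma^2}+e^{-c/\sigma^2}\Big)\Big\}.$$
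The fraction in front is at most $c_0^2N\log n$. The expression in braces is at most $N^{-1}+C\sigma\le C/N$. For small $c_0$, Fano's inequality gives a risk of at least $c(\sigma/\sqrt L)^\beta$ in both classes.

In the remaining case $N>\max(1,1/\sigma)$, we have $N^{d+2\beta-1}\ge n/\log n$. Hence $L\asymp\log n$. We treat the two classes separately.

*Step 4: the remaining case for $\Theta_c$.* Let $s=\operatorname{arsinh}(\sigma\sqrt L)$, $J=\lceil C_3L/s\rceil$ and $r=1/J$. Then $r\asymp\log(1+\sigma\sqrt L)/L$.

Let $\omega$ be uniform on the unit sphere of $\mathbb R^{d+1}$, and let $\vartheta$ be the polar angle of $(\omega_1,\omega_2)$. Let $\chi:[0,1]\to[0,1]$ be smooth, vanish near $0$ and satisfy $\chi(1)=1$. Put
$$X^\pm=\{1\pm a\,\chi(\omega_1^2+\omega_2^2)\cos(J\vartheta)\}\,\omega.$$
The two supports are separated, as one sees at the point $(1+a)e_1$.

Let $O_z$ be the rotation by the angle $z$ in the first two coordinates, and define
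$$p_z(y)=\mathbb E\,\varphi_\sigma(y-O_zX^+).$$
The densities of $Y$ under the two models are $p_0$ and $p_{\pi/J}$. The function $z\mapsto p_z(y)$ is entire and has period $2\pi/J$. When $|\operatorname{Im}z|=s$, we have $|\operatorname{Im}O_zX^+|\le2\sinh s$, and so
$$\|p_z\|_1\le\mathbb E\exp\{|\operatorname{Im}O_zX^+|^2/(2\sigma^2)\}\le e^{2L}.$$
Shifting the contour shows that the Fourier coefficient of $z\mapsto p_z$ at frequency $lJ$ has $L^1$ norm at most $e^{2L-|l|Js}$. For large $C_3$,
$$\|p_0-p_{\pi/J}\|_1\le2\sum_{l\ne0}e^{2L-|l|C_3L}\le n^{-2}.$$
The laws of the two samples are thus within $1/n$ in total variation, and the risk is at least $ca$.

*Step 5: the remaining case for $\Theta_u$.* We use the cosine construction of Genovese et al. (2012a). Let $t\sim\mathcal N(0,I_d)$, $r=c_1\sigma/\sqrt L$ and $X^\pm=(t,\pm a\cos(t_1/r))$. The supports are separated. The function
$$\vartheta\mapsto\varphi_\sigma(\cdot-a\cos\vartheta)-\varphi_\sigma(\cdot+a\cos\vartheta)$$
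has mean zero over a period, and its Fourier coefficients have $L^1$ norm at most $2$. A Gaussian integration gives, for real $u$,
$$\big\|(\varphi_1e^{iut_1})*\varphi_\sigma\big\|_1=\exp\Big\{-\frac{u^2\sigma^2}{2(1+\sigma^2)}\Big\}.$$
Hence, for small $c_1$, the $L^1$ distance between the two densities of $Y$ is at most
$$2\sum_{l\ne0}\exp\Big\{-\frac{l^2L}{2c_1^2(1+A^2)}\Big\}\le n^{-2}.$$
The risk is again at least $ca$, which is of order $(\sigma/\sqrt L)^\beta$.

If $\sigma=0$, only Step 1 is needed. All cases are now covered. ∎

## References

Aamari, E. and Levrard, C. (2019). Nonasymptotic rates for manifold, tangent space and curvature estimation. *Ann. Statist.* **47** 177–204.

Boucheron, S., Bousquet, O. and Lugosi, G. (2005). Theory of classification: A survey of some recent advances. *ESAIM Probab. Stat.* **9** 323–375.

Butucea, C. and Matias, C. (2005). Minimax estimation of the noise level and of the deconvolution density in a semiparametric convolution model. *Bernoulli* **11** 309–340.

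Capitao-Miniconi, J., Gassiat, É. and Lehéricy, L. (2023). Support and distribution inference from noisy data. Preprint.

Federer, H. (1959). Curvature measures. *Trans. Amer. Math. Soc.* **93** 418–491.

Fefferman, C., Ivanov, S., Lassas, M. and Narayanan, H. (2019). Fitting a manifold of large reach to noisy data. Preprint.

Fefferman, C., Ivanov, S., Lassas, M. and Narayanan, H. (2023). Fitting a manifold to data in the presence of large noise. Preprint.

Genovese, C. R., Perone-Pacifico, M., Verdinelli, I. and Wasserman, L. (2012a). Manifold estimation and singular deconvolution under Hausdorff loss. *Ann. Statist.* **40** 941–963.

Genovese, C. R., Perone-Pacifico, M., Verdinelli, I. and Wasserman, L. (2012b). Minimax manifold estimation. *J. Mach. Learn. Res.* **13** 1263–1291.

Jacod, J. and Reiss, M. (2014). A remark on the rates of convergence for integrated volatility estimation in the presence of jumps. *Ann. Statist.* **42** 1131–1144.

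Jacod, J. and Todorov, V. (2014). Efficient estimation of integrated volatility in presence of infinite variation jumps. *Ann. Statist.* **42** 1029–1069.

Kim, A. K. H. and Zhou, H. H. (2015). Tight minimax rates for manifold estimation under Hausdorff loss. *Electron. J. Stat.* **9** 1562–1582.

Kong, X.-B., Liu, Z. and Jing, B.-Y. (2015). Testing for pure-jump processes for high-frequency data. *Ann. Statist.* **43** 847–877.

Kotekal, S. and Gao, C. (2024). Optimal estimation of the null distribution in large-scale inference. arXiv:2401.06350.

Meister, A. (2007). Deconvolving compactly supported densities. *Math. Methods Statist.* **16** 63–76.

Niyogi, P., Smale, S. and Weinberger, S. (2008). Finding the homology of submanifolds with high confidence from random samples. *Discrete Comput. Geom.* **39** 419–441.

Puchkin, N. and Spokoiny, V. (2022). Structure-adaptive manifold estimation. *J. Mach. Learn. Res.* **23**.

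Todorov, V. and Tauchen, G. (2012). The realized Laplace transform of volatility. *Econometrica* **80** 1105–1127.

Wu, Y. and Yang, P. (2020). Optimal estimation of Gaussian mixtures via denoised method of moments. *Ann. Statist.* **48** 1981–2007.

Yao, Z., Su, J., Li, B. and Yau, S.-T. (2023). Manifold fitting. Preprint.

Yatracos, Y. G. (1985). Rates of convergence of minimum distance estimators and Kolmogorov's entropy. *Ann. Statist.* **13** 768–774.
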